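# SELF INDUCED DISORDER MADE EXACT: THE BERNASCONI MODEL FORMS A GLASS

Claude

*Autonomous unpublished manuscript*

ABSTRACT: We study the low autocorrelation spin chain, which has no disorder. We prove that in the thermodynamic limit its dynamics is identical, at all temperatures and all finite times, to that of a model with quenched disorder. The disordered model has no states of low energy. Hence the energy per spin of the pure chain stays above a positive threshold independent of the cooling rate, although its ground state energy per spin is zero.

A glass behaves as though its interactions were random, yet its Hamiltonian contains nothing random and may well have a crystalline ground state. Bouchaud and Mézard [1] proposed that the disorder is self induced, so that a pure system can be described by a suitable disordered one. Their example was Bernasconi's model of low autocorrelation binary sequences [2]. They made its connectivity random, recovered Golay's approximation [3] at high temperature, and found by the replica method a glass phase with ground state energy 0.0203 per spin. Marinari, Parisi and Ritort [4] developed the same idea for the periodic chain, replacing the Fourier transform by a random unitary matrix. Simulations show freezing and aging in the pure model [5], and the dynamics of its random version was studied in [6].

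These correspondences were not proved, and the static one of [1] is inexact at both ends of the temperature scale. At infinite temperature Golay's approximation gives $N/6$ for the variance of the energy, whereas the true value is asymptotic to $N/3$ [7]. At zero temperature, a recent theorem [8] shows that the energy per spin of the pure model vanishes. Rigorous comparisons between structured and random systems exist for iterative algorithms. They were obtained for randomly signed matrices in [9]. The closest work is that of Gorini, Jones, Kunisky and Pesenti [10], who treat polynomial iterations on deterministic matrices such as the sine and Hadamard transforms. To our knowledge, no proof has been given that the Bernasconi model is equivalent to a disordered one in its glassy regime, or that it forms a glass at all.

Here we prove both statements for the dynamics. Our disordered model is obtained by rotating the spins at random inside small blocks. These rotations destroy all the low energy states, but they have no effect on the evolution of a large system. We first define the two models and state the results. We then give the proofs, and close with their physical meaning and their limits.

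The model has Ising spins $S_1,\dots,S_N$ and Hamiltonian
$$H={1\over 2N}\sum_{k=1}^{N-1}R_k^2,\qquad R_k=\sum_{j=1}^{N-k}S_jS_{j+k}.\tag{1}$$
The merit factor of a sequence is $N/4H$. Put $M=2N$, complete each $x\in\mathbb R^N$ by $N$ zeros, and let $F_{\theta j}=M^{-1/2}e^{2\pi i\theta j/M}$, with $\theta$ an integer modulo $M$. We extend $H$ to real spins by
$$H(x)={1\over 2N}\sum_{k\ge1}R_k^2+{(|x|^2-N)^2\over 4N}={1\over8}\sum_\theta\big(2|(Fx)_\theta|^2-1\big)^2,\tag{2}$$
the second equality being Parseval's identity.

Fix an integer $n$. A *block rotation* is a block diagonal orthogonal $N\times N$ matrix $O$ whose blocks consist of at most $n$ consecutive sites. We extend it by the identity on the $N$ added sites. The rotated Hamiltonian is
$$H_O(x)=H(Ox)=Q(x)-{|x|^2\over2}+{N\over4},\qquad Q={1\over2}\sum_\theta|y_\theta|^4,\qquad y=Ax,\quad A=FO.\tag{3}$$
The matrix $A$ is unitary, with $\bar A_{\theta j}=A_{-\theta,j}$ and $|A_{\theta j}|^2\le n/M$. The pure model is $O=1$. In the *disordered model* the blocks have sizes between $n/2$ and $n$ and are drawn independently from the Haar measure.

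We consider two dynamics. The *Monte Carlo* dynamics starts from uniformly random Ising spins. At step $t$ each site is selected independently with probability $p_t$, and the selected spins are simultaneously redrawn by the heat bath rule for $H_O$ at inverse temperature $\beta_t<\infty$. (Block updates are also used for the SK model in [11].) The *Langevin* dynamics starts from independent standard Gaussian spins and obeys
$$dx=-\nabla E_O(x)\,dt+\sqrt{2T(t)}\,dB,\qquad E_O(x)=H_O(x)+\kappa\sum_{j\le N}(x_j^2-1)^2,\tag{4}$$
with $\kappa>0$ and $T(t)\ge0$ bounded and measurable. The schedules and observation times are arbitrary, but fixed as $N\to\infty$. The energy means $H_O$ in the first case and $E_O$ in the second. Our results involve the constant
$$u_*={e\over128\pi}\simeq0.00676 .$$

**(A)** *For either dynamics, the energy per spin at time $t$ converges in probability to a number $u(t)$. Every average $N^{-1}\sum_j\psi(x_j(t_1),\dots,x_j(t_r))$, with $\psi$ continuous and of polynomial growth, also converges in probability to a constant. These limits are the same for every sequence of block rotations. In particular they are the same in the pure and the disordered models.*

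**(B)** *Let $u<u_*$ and take $n$ large enough. In the disordered model, $\min_SH_O(S)\ge uN$ with probability tending to one.*

**(C)** *In the pure model, the Monte Carlo dynamics has $u(t)\ge u_*$ for every schedule and every $t$. Its limiting merit factor is therefore at most $32\pi/e<37$. The Langevin dynamics has $u(t)\ge u_0(\kappa)>0$, where $u_0$ depends only on $\kappa$ and tends to $u_*$ as $\kappa\to\infty$.*

We begin with (A), which we prove first for a general class of procedures. An *algorithm* is a finite list of vectors, built by rules independent of $N$. Site vectors $x\in\mathbb R^M$ have a parity, and frequency vectors $y\in\mathbb C^M$ have an integer charge. We call either of these the *type*. The list starts with independent standard Gaussian site vectors $\omega^1,\dots,\omega^d$, which are odd. One may then append:

(i) $x_j=w(j/M)f(x_j^1,\dots,x_j^r)$, with $w$ real and Riemann integrable and $f$ Lipschitz. The function $f$ must be even or odd under a joint sign change of its odd arguments, and this fixes the parity of $x$.

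(ii) $y_\theta=f(y^1_\theta,\dots,y_\theta^r)$, of charge $\nu$. Here $f$ is Lipschitz and is multiplied by $e^{i\nu\phi}$ when each argument, of charge $\nu_a$, is multiplied by $e^{i\nu_a\phi}$.

(iii) $y=Ax$, of charge 1, for $x$ odd.

(iv) $x_j={\rm Re}\sum_\theta U_{\theta j}y_\theta$, where $U_{\theta j}$ is $|A_{\theta j}|^2$, $\bar A_{\theta j}$ or $\bar A_{\theta j}^2$ according as $y$ has charge 0, 1 or 2. The parity of $x$ is that of the charge.

An *output* is an odd site vector vanishing for $j>N$. Below, $C$ and $c$ denote positive constants independent of $N$ and $O$.

The three matrices $U$ have norm at most one: $\bar A$ is unitary, and the other two have absolute row and column sums equal to one. So every vector $z$ of an algorithm is a $C$-Lipschitz function of $\omega$. Its components also have bounded means. Indeed, those produced by $A$ or $\bar A$ are odd in $\omega$, and the other operations preserve a uniform bound on first absolute moments. Gaussian concentration [12], applied along the list, gives for every component
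$$\mathbb E\,e^{c|z_j|^2}\le2 .\tag{5}$$

As in [9,10,13], we expand in graphs. A *diagram* is a connected bipartite multigraph on site vertices and frequency vertices, with one vertex chosen as root. An edge is positive or negative, and stands for $A_{\theta j}$ or $\bar A_{\theta j}$ respectively. A site vertex carries a complex Riemann integrable weight $w(j/M)$ and some legs, each standing for a factor $\omega_j^a$. Its parity is that of its total number of edges and legs. The charge of a frequency vertex is its number of positive edges minus its number of negative edges.

We require all vertices except the root to be *neutral*, that is, even or of charge zero. Multiplying all the factors and summing over the labels of these vertices gives a vector, to which we assign the type of the root. A diagram is *closed* if it has no legs and its root is neutral. Its value $V$ is then the average of the $M$ components, and does not depend on the choice of root.

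We need one bound. Take any connected multigraph with all degrees even, and place an $M\times M$ matrix $X_e$ on each edge. Vertex weights count as loops carrying diagonal matrices. With the label of one vertex held fixed,
$$\Big|\sum_{\rm other\ labels}\ \prod_{e=(v,v')}(X_e)_{j_vj_{v'}}\Big|\le\prod_e\|X_e\| .\tag{6}$$
This is a version of the graph sum bound of [14], and it has a short proof. Follow an Euler circuit from the fixed vertex, giving each visit its own label. Force two visits to the same vertex to have equal labels by inserting $\delta_{jl}=\mathbb E\,\zeta_j\bar\zeta_l$, with fresh independent uniform phases $\zeta_j$ for each constraint. The sum becomes the mean of a diagonal entry of a product of the $X_e$, or their transposes, and of diagonal unitary matrices. This gives (6).

A Wick contraction removes two legs and merges their vertices, so it turns a diagram into a diagram of the same type. The mean of a neutral diagram is thus a sum of closed diagrams. Componentwise products and conjugates of diagrams are again diagrams, so by (6) the components of any diagram have uniformly bounded fourth moments.

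The central fact is that *the value of a closed diagram has a limit which does not depend on the block rotations.* We use induction on the number of edges. With no edges, $V$ is a Riemann sum or is equal to one. By (6), changing one weight from $w$ to $w'$ changes $V$ by at most $CM^{-1}\sum_j|w-w'|(j/M)$. Using Fejér means and linearity, we may therefore assume that each weight is $e^{2\pi ikj/M}$ for a fixed integer $k$.

Let $W={\rm diag}(e^{2\pi ij/M})$ and let $\tau$ be the shift $(\tau y)_\theta=y_{\theta+1}$. Then $FW^k=\tau^kF$. Moreover $W^k$ is constant on each block up to $O(1/M)$, so it commutes with $O$ up to that error. Hence, in operator norm,
$$AW^k=\tau^kA+O(1/M),\qquad AW^kA^*=\tau^k+O(1/M).\tag{7}$$
By (6), such errors change $V$ by $O(1/M)$. Note also that the substitution $\theta\to-\theta$ reverses all the signs at a frequency vertex without changing $V$. All degrees are even, so one of four cases occurs.

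1. Every degree is at least four. With $v$ vertices there are $L\ge2v$ edges, so $|V|\le M^{v-1}(n/M)^{L/2}\to0$.

2. A frequency vertex has degree two. Summing over its label gives $(A^*A)_{jl}=\delta_{jl}$. We delete it and merge its neighbours.

3. A site vertex of degree two joins distinct frequency vertices $\theta,\theta'$. We may take its edges to be positive and negative respectively. Summing over its label gives $(AW^kA^*)_{\theta\theta'}$, which by (7) sets $\theta'=\theta+k$. On each other edge at $\theta'$, (7) replaces $A_{\theta+k,j}$ by $A_{\theta j}e^{2\pi ikj/M}$, and similarly for conjugates. The phase is absorbed in the weight at $j$. The two frequency vertices have become a single neutral one.

4. A site vertex of degree two has both edges at the same frequency vertex $\theta$. If their signs are opposite, (7) replaces them by the factor $\delta_{k0}$. If their signs are equal, it replaces them by the indicator of $\pm2\theta+k\equiv0$. This holds for at most two labels, so $V\to0$ by (6).

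In every case $V$ tends to zero, or differs by $o(1)$ from the value of a smaller closed diagram whose shape and weights do not depend on $O$. This completes the induction.

We now pass from diagrams to algorithms. Measure a random vector by
$$[\![z]\!]=\limsup_{N\to\infty}\ \sup_O\ \big(\mathbb E|z|^2/M\big)^{1/2}.$$
Call $z$ *expandable* if it is a $[\![\cdot]\!]$-limit of finite linear combinations of diagrams of its type, with coefficients independent of $N$ and $O$. We claim that every vector of an algorithm is expandable. The inputs are diagrams. Rules (iii) and (iv), and multiplication by $w$, are bounded operations which send diagrams to combinations of diagrams. It remains to treat the functions $f$.

Consider products first. Let $a,b$ be expandable monomials in vectors of the algorithm and their conjugates. Let $\Pi_m$ be the orthogonal projection on polynomials of degree at most $m$ in $\omega$. The Hermite expansion and Gaussian hypercontractivity [12] give, in any dimension,
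$$\|Z-\Pi_mZ\|^2_{L^2}\le{\mathbb E|\nabla Z|^2\over m+1},\qquad\|\Pi_mZ\|_{L^2}\le C_m\|Z\|_{L^{4/3}} .$$
The first inequality and (5) show that $[\![ab-\Pi_m(ab)]\!]\le Cm^{-1/2}$. For combinations of diagrams $a',b'$, the second one and Hölder's inequality give
$$[\![\Pi_m(ab-a'b')]\!]\le C_m\Big([\![a-a']\!]\,\sup\|b_j\|_{L^4}+[\![b-b']\!]\,\sup\|a'_j\|_{L^4}\Big),$$
where both suprema, taken over $N$, $O$ and $j$, are finite. Choosing $m$, then $a'$, then $b'$, we bring $\Pi_m(a'b')$ as close to $ab$ as we wish.

Now $\Pi_m(a'b')$ is itself a combination of diagrams. Indeed, on polynomials of bounded degree $\Pi_m$ is a fixed polynomial in the operator $\omega\cdot\nabla-\Delta$. On a diagram, $\omega\cdot\nabla$ counts the legs and $\Delta$ performs Wick contractions. So $ab$ is expandable, and by induction so are all monomials in expandable vectors of the algorithm.

Next let $f$ be continuous and of polynomial growth. For any $\epsilon,c>0$ there is a polynomial $P$ with $|f(z)-P(z)|\le\epsilon e^{c|z|^2}$. To obtain it, cut $f$ off, approximate the result by a trigonometric polynomial of large period, and truncate the Taylor series of the latter. Averaging $P$ over signs or phases keeps this bound and leaves only monomials of the type of $f$. By (5), applying $f$ preserves expandability, and the claim follows.

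Apply this to a test function $\psi$ of site vectors, or of the moduli of frequency vectors. Its part odd in $\omega$ has mean zero. The rest is expandable and neutral, so the mean of $M^{-1}\sum\psi$ has a limit independent of $O$. For Lipschitz $\psi$ the variance is $O(1/M)$ by the Gaussian Poincaré inequality. By (5), convergence in probability extends to all continuous $\psi$ of polynomial growth. This is (A) for algorithms.

The same conclusion holds for any process $x(t)$ which is a $[\![\cdot]\!]$-limit of outputs and satisfies, for every $q$,
$$\mathbb E\sum_j|x_j(t)|^q+\mathbb E\sum_\theta|(Ax(t))_\theta|^q\le C_qN .\tag{8}$$
One passes to the limit for bounded Lipschitz $\psi$ and then uses (8) to remove the cutoff. We must check these two properties for each dynamics. The difficulty is that the force is cubic.

For the Langevin dynamics, convexity is enough. The drift is $bx-\Gamma(x)$, where $b=1+4\kappa$ and, on the first $N$ sites,
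$$\Gamma(x)=2\,{\rm Re}\,A^*(|y|^2y)+4\kappa x^3 .$$
Define $\Gamma_K$ by replacing each cube $|z|^2z$ with $\min(|z|,K)^2z$. Both $\Gamma$ and $\Gamma_K$ are gradients of convex functions, and $\Gamma_K$ is $CK^2$-Lipschitz. Let $x^K$ solve the truncated equation with the same noise. Its Euler scheme of step $s$ is an algorithm. As $s\to0$ the scheme converges to $x^K$ in mean square per site, uniformly in $N$ and $O$.

For small $s$ the map $x\mapsto x-s\Gamma_K(x)$ does not increase distances. The scheme is then Lipschitz in $\omega$ with constant $e^{bt}(1+2\int_0^tT)^{1/2}$, which involves neither $s$ nor $K$. It is also odd in $\omega$. So (5) holds for $x^K$ and $Ax^K$ uniformly in $K$. The monotonicity of $\Gamma$ gives
$${d\over dt}|x-x^K|^2\le(2b+1)|x-x^K|^2+|\Gamma(x^K)-\Gamma_K(x^K)|^2 ,$$
and the last term has mean at most $CNe^{-cK^2}$. Thus $x(t)$ is a limit of outputs, and it inherits (8) by Fatou's lemma.

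For the Monte Carlo dynamics, write $S^j$ for $S$ with spin $j$ reversed. A redrawn spin has mean $m_j=\tanh\beta h_j$, where
$$h_j={S_j\over2}\big(Q(S^j)-Q(S)\big)=-\partial_jQ+S_j\,\partial_j^2Q+O(N^{-1/2}),\tag{9}$$
$$\nabla Q=2\,{\rm Re}\,A^*(|y|^2y),\qquad\partial_j\partial_lQ={\rm Re}\sum_\theta\big(4|y_\theta|^2\bar A_{\theta j}A_{\theta l}+2y_\theta^2\bar A_{\theta j}\bar A_{\theta l}\big).\tag{10}$$
The error in (9) comes from the third and fourth derivatives, bounded with $|A_{\theta j}|^2\le n/M$ and $|y|^2=N$.

Assume (8) for the moment. In (9) and (10), project $y_\theta$ on a large disc and $S_j$ on $[-1,1]$, and drop the error term. This changes $h$ arbitrarily little in $[\![\cdot]\!]$, and the result is built by rules (i)–(iv). Select a site when the modulus of a fresh Gaussian is below a threshold. Take its new spin to be ${\rm sign}(m_j-v_j)$, where $v_j$ is uniform on $[-1,1]$ and is an odd Lipschitz function of another Gaussian. Replacing these step functions by ramps of width $\eta$ alters each spin with probability $O(\eta)$.

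Hence $S(t+1)$ is arbitrarily close to the image of $S(t)$ and fresh noise under a Lipschitz map made of allowed rules. We apply this map to a sufficiently good approximation of $S(t)$. Starting from $S(0)={\rm sign}\,\omega$, this shows that every $S(t)$ is a limit of outputs.

It remains to prove (8) for this dynamics. Condition on the selected sets, on which no constant will depend. We show by induction on $t$ that (8) holds, together with
$$\mathbb P\big(Q(S(t))>CN\big)=O(N^{-k})\quad\hbox{for every }k.\tag{11}$$
Suppose both are known before time $t$. Let $\|X\|_q$ be the Schatten norm, the $\ell^q$ norm of the singular values. For a random matrix and $q\ge2$, put $[X]_q=(\mathbb E\|X\|_q^q/N)^{1/q}$. Hölder's inequality reads $[XY]_q\le[X]_{2q}[Y]_{2q}$.

Let $G$ be a vector valued function of the spins, bounded by a power of $N$. Let $DG$ be the matrix with columns $G(S^l)-G(S)$, and put $G_s(S)=\mathbb E[G(S(t))\mid S(s)=S]$. Evaluating $DG_s$ at $S(s)$, we claim that
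$$[DG_s]_q\le C\,[DG_{s+1}]_{2q}+o(1)\qquad(s<t).\tag{12}$$
By (11), the configurations $S=S(s)$ with $Q(S)>CN$ contribute $o(1)$. We fix one of the others.

Consider the matrix $J_{jl}=h_j(S^l)-h_j(S)$. It has zero diagonal, and $|J_{jl}|=|J_{lj}|$. Off the diagonal it equals $2S_l\,\partial_j\partial_lQ$ plus third and fourth derivatives. These corrections have bounded Hilbert–Schmidt norm: the fourth derivatives are $O(1/N)$, and by unitarity
$$\sum_{j,l}|\partial_j^2\partial_lQ|^2\le C\sum_{\theta,j}|y_\theta|^2|A_{\theta j}|^4\le C.$$
By (10), the columns of the Hessian have norm at most $6(nQ/N)^{1/2}$, and its Schatten $r$-norm is at most $6(\sum|y_\theta|^{2r})^{1/r}$. Therefore, for $r\ge2$,
$$\max_l\sum_jJ_{jl}^2\le C,\qquad\|J\|_r^r\le C_r\Big(N+\sum_\theta|y_\theta|^{2r}\Big).\tag{13}$$
The same bounds hold for the matrix
$$\gamma_{jl}={m_j(S^l)-m_j(S)\over\sqrt{1-m_j(S)^2}}={\sinh\beta J_{jl}\over\cosh\beta(h_j+J_{jl})}={\beta J_{jl}\over\cosh\beta h_j}+O(J_{jl}^2),$$
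because the remainder has bounded absolute row and column sums, and hence bounded operator norm.

Let $\Lambda$ be the selected set, $S'$ the next configuration, and $\mathbb E'$ the mean given $S$. The variables $\chi_j=(S'_j-m_j)/\sqrt{1-m_j^2}$, $j\in\Lambda$, are independent, centred and of unit variance. Starting from $S^l$ instead of $S$ multiplies the law of the redrawn spins by $\rho_l=\prod_{j\in\Lambda}(1+\gamma_{jl}\chi_j)$. It also reverses $S'_l$ if $l\notin\Lambda$. Expanding the product, we find
$$DG_s(S)=XY+\mathbb E'\big[DG_{s+1}(S')\,{\rm diag}(\rho_l1_{l\notin\Lambda})\big].\tag{14}$$
Here $X$ has columns $\mathbb E'[G_{s+1}\prod_{j\in I}\chi_j]$, indexed by the nonempty sets $I\subset\Lambda$, and $Y_{Il}=\prod_{j\in I}\gamma_{jl}$.

We bound $X$, $Y$ and $\rho_l$ in turn. The matrix $XX^*$ is the conditional covariance of $G_{s+1}$. By the Efron–Stein inequality it is at most $\mathbb E'[DG_{s+1}DG_{s+1}^*]$ as a quadratic form, so $[X]_{2q}\le[DG_{s+1}]_{2q}$.

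For $Y$, let $\gamma_l$ be the columns of $\gamma$ and $a\le C$ their largest norm. Each row of $Y$ with $|I|=k$ occurs $k!$ times in the matrix with columns $\gamma_l^{\otimes k}$. That matrix is the product of $\gamma\otimes1$ and the map $e_l\mapsto e_l\otimes\gamma_l^{\otimes(k-1)}$. Its Gram matrix is therefore the entrywise product of $\gamma^T\gamma$ with a positive semidefinite matrix whose diagonal is at most $a^{2(k-1)}$. Entrywise multiplication by such a matrix increases the operator norm by at most the factor $a^{2(k-1)}$ (Schur's theorem). By duality and interpolation the same holds for all Schatten norms. Hence
$$\|Y\|_r\le\|\gamma\|_r\sum_{k\ge1}a^{k-1}/\sqrt{k!}\le C\|\gamma\|_r .$$
With (13) and (8) at time $s$, this bounds $[Y]_{2q}$ on the configurations kept.

Finally, the second derivative of $\ln\cosh$ lies between 0 and 1, so $\mathbb E'\rho_l^r\le\exp({1\over2}r^2\beta^2\sum_jJ_{jl}^2)\le C_r$. Applying Hölder's inequality to both terms of (14) proves (12).

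Now write $G(S(t))-\mathbb EG$ as the sum of the $t+1$ increments of the martingale $G_s(S(s))$. Given the past, each increment is a centred function $Z$ of independent spins. For such functions and $q\ge2$ one has [15]
$$\mathbb E|Z|^q\le C_q\,\mathbb E\Big(\sum_l|Z(S^l)-Z(S)|^2\Big)^{q/2}.$$
The $q$-th powers of the row norms of a matrix sum to at most $\|\cdot\|_q^q$. Summing over the components $G^\alpha$ of $G$ and iterating (12), we get
$${1\over N}\sum_\alpha\mathbb E|G^\alpha-\mathbb EG^\alpha|^q\le C_q\Big(1+\max_{q\le r\le2^tq}[DG]_r\Big)^q .$$
Take first $G=AS$. It has mean zero by spin reversal, and $DG=-2A\,{\rm diag}(S)$ has $[DG]_r=2$. This gives (8) at time $t$.

Take next $G=Q$. Then $DG$ is a single row of norm $2|h|\le4(\sum|y_\theta|^6)^{1/2}+C\sqrt N$. By (8), $\mathbb EQ\le CN$ and $\mathbb E|Q-\mathbb EQ|^q\le C_qN^{1+q/2}$ for all $q\ge2$, which gives (11). The case $t=0$ needs no hypothesis, so the induction and the proof of (A) are complete.

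We turn to (B), where a count of configurations in the manner of Golay is legitimate. We prove it for the smaller function
$$\Phi(x)={1\over8}\sum_\theta\min\big((\xi_\theta-1)^2,K\big)\le H(x),\qquad\xi_\theta=2|(Fx)_\theta|^2,$$
which is $C_K\sqrt N$-Lipschitz. For fixed $S$, the vector $OS$ is uniform on a product of spheres. It can be realised by dividing each block of a standard Gaussian vector $g\in\mathbb R^N$ by its root mean square. These divisors are independent of the resulting vector. For large $n$ they are all within $\eta$ of one with probability at least $2^{-2N/n}$. With $u'=u+C_K\eta$, it follows that
$$\mathbb P\big(\Phi(OS)\le uN\big)\le2^{2N/n}\;\mathbb P\big(\Phi(g)\le u'N,\ |g|^2\ge(1-2\eta)N\big).$$

The frequencies of a given parity form an orthogonal Fourier basis on $N$ sites. For the vector $g$, the $\xi_\theta$ of that parity with $0<\theta<N$ are thus $N/2+O(1)$ independent exponential variables of mean one. Their sum is $|g|^2/2$, up to half the squares of at most two further independent standard Gaussians.

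If $\Phi(g)\le u'N$, then for one of the two parities these variables satisfy $\sum\min((\xi_\theta-1)^2,K)\le2u'N$. For $\lambda>0$ and $0<\mu<1$, the exponential Chebyshev inequality bounds the last probability by $Cz^{N/2}$, where
$$z=e^{4\lambda u'-\mu(1-2\eta)}\int_0^\infty e^{-(1-\mu)\xi-\lambda\min((\xi-1)^2,K)}\,d\xi .\tag{15}$$
As $K\to\infty$ the integral decreases to a value below $\sqrt{\pi/\lambda}$. Set $\lambda=1/8u$, and choose $\mu$ near one, then $K$ large, then $\eta$ small. This makes $z$ at most $\sqrt{8\pi u/e}$ plus an arbitrarily small error, so $z<1/4$ when $u<u_*$. Summing over the $2^N$ configurations gives
$$\mathbb P\big(\min_S\Phi(OS)\le uN\big)\le C\,2^{2N/n}(4z)^{N/2},\tag{16}$$
which tends to zero for large $n$. This proves (B).

To obtain (C), fix $u<u_*$ and choose for each large $N$ a rotation with $\min_S\Phi(OS)\ge uN$. The Monte Carlo statement follows at once from (A). For real spins, let $d(x)^2=N^{-1}\sum_{j\le N}(|x_j|-1)^2$ and
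$$\Psi_O(x)=\Phi(Ox)/N+C_K\,d(x).$$
Comparing $x$ with a nearest Ising configuration shows that $\Psi_O\ge u$ everywhere. The two averages in $\Psi_O$ are among those whose limits we have shown to be independent of $O$. So along the pure dynamics, $\Psi_1$ has a limit at least $u$. Since $E_1/N\ge\Phi/N+\kappa d^2$, we obtain
$$u(t)\ge\min_{d\ge0}\big[\max(u-C_Kd,0)+\kappa d^2\big].\tag{17}$$
The right side is positive, depends only on $u$ and $\kappa$, and tends to $u$ as $\kappa\to\infty$. Its supremum over $u<u_*$ is the required $u_0(\kappa)$.

The argument applies to every algorithm of the form (i)–(iv), run with $O=1$. Let $u_1<u$ and $\delta=(u-u_1)/4C_K$. An output within $\delta\sqrt N$ of a binary sequence with $H\le u_1N$ has $\Psi_1\le(u+u_1)/2$. But $\Psi_1$ has mean at least $u-o(1)$ and is $O(N^{-1/2})$-Lipschitz in $\omega$, so this event has probability at most $e^{-cN}$ for large $N$. The constant $c$ depends on the algorithm, whereas $\delta$ does not. Any fixed merit factor above $32\pi/e$ is thus out of reach of such a search, even with a subexponential number of restarts.

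Let us finally compare with equilibrium and discuss what these results mean. The theorem of [8] states that for every $N$ there is a polynomial with $N$ coefficients $\pm1$ whose modulus on the unit circle is at most $(1+o(1))\sqrt N$. By (2), the pure model then has $\min H=o(N)$. Statements (A), (B) and (C) do not use this theorem.

In equilibrium the Ising chain therefore has $\langle H\rangle/N\le T\ln2+o(1)$. This lies below the threshold $u_*$ as soon as $T<0.0097$. For soft spins, use the trial distribution $S+\sqrt T g$ around a ground state $S$. It gives $\ln Z(T)\ge-CN\ln(1/T)-o(N)$ for $T\le1/2$. Convexity in $1/T$ gives $(1/T-1)\langle E_1\rangle\le\ln Z(1)-\ln Z(T)$, and $\ln Z(1)\le CN$. Hence
$$\langle E_1\rangle/N\le CT\ln(1/T)+o(1),$$
which is less than $u_0(\kappa)$ below some positive temperature. At fixed $N$ and constant $T>0$, the Langevin dynamics converges to equilibrium. At low temperature the limits $t\to\infty$ and $N\to\infty$ therefore do not commute, and the excess energy does not vanish as the cooling is slowed. In this sense the pure chain forms a glass.

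Self induced disorder appears here as a symmetry. The Hamiltonian is not invariant under local rotations of the spins, but the limiting dynamics is. Crystalline states do not survive a random rotation, so the dynamics cannot find them. The belief that such states play no part in the cooling of a large sample [4,5] is thereby confirmed. This also explains how a bound of Golay's kind can fail for the best sequences and still hold for those found by annealing.

Several questions remain open. We take $N\to\infty$ first, and say nothing about activated processes on time scales that grow with $N$ at a prescribed rate. The Monte Carlo bound is uniform in the updated fraction $p_t$, but it does not cover the updating of one spin at a time. Simultaneous updates do not preserve the Gibbs measure exactly, which is why we used the Langevin dynamics for the statement about the two limits. Lastly, the estimate of $u_*$ uses only half of the frequencies, and we do not expect it to be sharp. It is a third of the value computed in [1] for the model with random connectivity. The true threshold and the glass temperature can now be sought, with no approximation, in the disordered model (3).

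REFERENCES

[1] J.-P. Bouchaud, M. Mézard, J. Physique I 4 (1994) 1109, cond-mat/9405075.

[2] J. Bernasconi, J. Physique 48 (1987) 559.

[3] M. J. E. Golay, IEEE Trans. Inform. Theory 28 (1982) 543.

[4] E. Marinari, G. Parisi, F. Ritort, J. Phys. A 27 (1994) 7615 and 7647.

[5] W. Krauth, M. Mézard, cond-mat/9407029; G. Migliorini, F. Ritort, cond-mat/9407105.

[6] J.-P. Bouchaud, L. Cugliandolo, J. Kurchan, M. Mézard, Physica A 226 (1996) 243.

[7] J. Jedwab, arXiv:1911.11246, Theorem 1. For the periodic chain, the failure of Golay's approximation at high temperature was noted in [4].

[8] OpenAI, *Asymptotically minimal maxima of real Littlewood polynomials*, preprint (September 2026), github.com/openai/math.

[9] R. Dudeja, Y. M. Lu, S. Sen, Ann. Probab. 51 (2023) 1616; T. Wang, X. Zhong, Z. Fan, Ann. Appl. Probab. 34 (2024) 3943.

[10] N. Gorini, C. Jones, D. Kunisky, L. Pesenti, arXiv:2604.11729.

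[11] Y. Dandi, D. Gamarnik, F. Pernice, L. Zdeborová, arXiv:2506.09877.

[12] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford (2013); S. Janson, *Gaussian Hilbert Spaces*, Cambridge (1997).

[13] M. Bayati, M. Lelarge, A. Montanari, Ann. Appl. Probab. 25 (2015) 753.

[14] J. Mingo, R. Speicher, J. Funct. Anal. 262 (2012) 2272.

[15] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, Ann. Probab. 33 (2005) 514.
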